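\documentclass[11pt,a4paper]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}_p}
\def\sph{\mathbb{S}}
\def\THH{\mathsf{THH}}
\def\cL{\mathcal{L}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\rot{\mathrm{rot}}
\def\op{\mathrm{op}}
\def\Ext{\mathrm{Ext}}
\def\RHom{\mathrm{RHom}}
\def\leq{\leqslant}
\def\geq{\geqslant}

\begin{document}
\title{The Segal conjecture for Loday constructions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a connective commutative ring spectrum with $\pi_0(R)/p=\F$. We show that topological Hochschild homology of $R$ satisfies the Segal conjecture with all bounded below coefficients if and only if every Milnor primitive is $R$-linear. In that case the genuine and the homotopy fixed points of the equivariant Loday construction $\cL^G_X(R)$ agree $p$-adically, for every finite $p$-group $G$ and for a class of free $G$-spaces $X$ that includes graphs, oriented surfaces and tori with translation action. This applies to all iterated topological Hochschild homologies of $MU$. The proof identifies the obstruction to the Segal conjecture with a topological Hochschild cohomology spectrum of $\F$.
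\end{abstract}

\maketitle

\section{Introduction}

We study when the fixed points of an equivariant Loday construction can be computed as homotopy fixed points. Lindenstrauss, Richter and Zou \cite{lrz} define Loday constructions of Tambara functors and show that they describe $\underline{\pi}_0$ of the Loday constructions $\cL_X^G(R)$ of ring spectra. Their description concerns genuine fixed points, as do covering homology and higher topological cyclic homology \cite{bcd,cdd}. The chromatic calculations for tori, from Veen \cite{veen} to Zha \cite{zha}, concern homotopy fixed points. For a $p$-group $G$, the \emph{Segal conjecture} for $\cL^G_X(R)$ is the statement that
\begin{equation}\label{eq:segal}
\cL_X^G(R)^G\longrightarrow \cL_X^G(R)^{hG}
\end{equation}
is a $p$-adic equivalence.

For the sphere spectrum this is Carlsson's theorem \cite{carlsson}, which rests on \cite{lin,gun,agm}. For $X=G$ it is the Segal conjecture for smash powers, proved for $G=C_p$ in \cite{lnr12,ns} and for all $p$-groups, under a finite type hypothesis, by Bergsaker and Rognes \cite{br}. For the circle it was proved by Lun{\o}e-Nielsen and Rognes for $MU$ and $BP$ \cite{lnr11}, by Angelini-Knoll and Quigley for Ravenel's spectra $X(n)$ \cite{akq}, and by Nikolaus and Scholze for spherical group rings of connected loop spaces \cite[\S IV.3]{ns}. For $\F$ and $BP\langle n\rangle$ there are versions that hold in large degrees \cite{hm,hw22}. We know of no earlier criterion for which rings satisfy the conjecture, and of no earlier result for $MU$ on a torus of dimension at least two.

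Our main result, Theorem \ref{thm:main}, supplies both. Let $R$ be connective and commutative with $\pi_0(R)/p=\F$. The Segal conjecture holds for $\THH(R)$ with all bounded below coefficients \emph{if and only if} every Milnor primitive $Q_n$ is a map of $R$-modules. In that case \eqref{eq:segal} is a $p$-adic equivalence for every finite $p$-group $G$ and every $X$ that we call circular. The condition on $R$ holds for every ring that maps to $MU$, and every torus is circular for each of its finite $p$-subgroups. No finite type hypothesis is needed.

Section \ref{sec:def} contains the definitions and the statement. In Section \ref{sec:cyclic} we extend the cyclic smash products of Lindenstrauss and McCarthy \cite{lm} to groups that surject onto $C_p$. Their trace property is familiar for cyclic groups \cite{kmn}, and our reduction to Eilenberg--Mac\,Lane coefficients follows \cite[\S III.1]{ns}. In Section \ref{sec:field} we identify the obstruction for $C_p$ with a topological Hochschild cohomology spectrum of $\F$. The idea of deducing a case of the Segal conjecture from B\"okstedt periodicity appears, with a different argument, in work of Hahn and Wilson \cite{hw21}.

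In Section \ref{sec:groups} we pass from $C_p$ to all $p$-groups by applying the result for $C_p$ to group rings. This is why we also treat associative ring spectra. The proof is completed in Section \ref{sec:proof}. It does not use the Segal conjecture for spheres or smash powers, and it contains those theorems for $p$-groups as special cases. Section \ref{sec:examples} gives examples and shows that the hypothesis on $X$ cannot be dropped.

\section{Definitions and the main theorem}\label{sec:def}

Fix a prime $p$ and put $C=\Z/p$. We write $\F$ for the field and for its Eilenberg--Mac\,Lane spectrum. A map is a $p$-adic equivalence if it is an equivalence modulo $p$. Ring spectra are associative unless we say that they are commutative.

We model genuine $G$-spectra by orthogonal spectra with $G$-action, so smash powers indexed by free $G$-sets are Hill--Hopkins--Ravenel norms. All smash products and fixed points are derived. Concretely, we use flat models with flat unit maps, for which smash powers are homotopy invariant and the geometric diagonal is an equivalence; see \cite{bds} and \cite[Appendix B]{hhr}.

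Let $R$ be a commutative ring spectrum, $M$ an $R$-module, $X$ a free simplicial $G$-set and $S\subset X_0$ a finite $G$-subset. We identify $S$ with its iterated degeneracies. The \emph{Loday construction with coefficients in $M$ at $S$} is the $G$-spectrum
\[
\cL^G_{X,S}(R;M)=\bigl|\,[q]\mapsto M^{\wedge S}\wedge R^{\wedge (X_q\smallsetminus S)}\,\bigr|.
\]
Infinite smash powers are colimits of finite ones. For $S=\varnothing$ we write $\cL_X^G(R)$. This is the realization of the construction of \cite[\S 6]{lrz}, with $G$ acting trivially on the underlying spectrum of $R$. We use three standard properties.
\begin{enumerate}
\item[(L1)] The restriction of $\cL^G_{X,S}(R;M)$ to $H\leq G$ is $\cL^H_{X,S}(R;M)$.
\item[(L2)] A weak equivalence of free simplicial $G$-sets under $S$ induces an equivalence of $G$-spectra. For $S=\varnothing$ this is \cite[Proposition 6.1]{lrz}, and the general case follows by applying $M^{\wedge S}\wedge_{R^{\wedge S}}(-)$.
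\item[(L3)] If $L\leq G$ has Weyl group $W$, the geometric diagonal \cite{bds,hhr} gives an equivalence of $W$-spectra $\Phi^L\cL^G_{X,S}(R;M)\simeq\cL^W_{X/L,S/L}(R;M)$.
\end{enumerate}

Let $S^1_\rot$ be the circle, triangulated as a $p$-gon, with $C$ acting by rotation.

\begin{defn}
Let $G$ be a finite $p$-group. A free simplicial $G$-set $X$ is \emph{circular} if every non-trivial subgroup $H\leq G$ has a surjection $H\to C$ for which there is an $H$-map $|X|\to S^1_\rot$.
\end{defn}

\begin{thm}\label{thm:main}
Let $R$ be a connective commutative ring spectrum with $\pi_0(R)/p\cong\F$. The following are equivalent.
\begin{enumerate}
\item Every Milnor primitive $Q_n\colon\F\to\Sigma^{2p^n-1}\F$, $n\geq0$, underlies a map of $R$-modules.
\item For every bounded below $R$-bimodule $M$, the Frobenius map
\[
\THH(R;M)\longrightarrow\THH(R;M^{\wedge_Rp})^{tC}
\]
is a $p$-adic equivalence.
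\item For every finite $p$-group $G$, every circular $X$, every finite $G$-subset $S\subset X_0$ and every bounded below $R$-module $M$, the map
\[
\cL^G_{X,S}(R;M)^G\longrightarrow\cL^G_{X,S}(R;M)^{hG}
\]
is a $p$-adic equivalence.
\item The map $\THH_*(R;\F)\to\THH_*(\F)$ is zero in positive degrees.
\end{enumerate}
\end{thm}

\section{Cyclic smash products}\label{sec:cyclic}

\subsection{The defect}
For a $C$-spectrum $Z$ put $\delta(Z)=F(\widetilde{E}C,Z)^C$. This is the fibre of $Z^C\to Z^{hC}$, and also the fibre of $\varphi\colon\Phi^CZ\to Z^{tC}$. The functor $\delta$ is exact, preserves limits and vanishes on induced spectra.

Now fix an extension $1\to K\to G\to C\to1$ of finite $p$-groups. Let $\cF$ be the family of subgroups $H\leq G$ with $H\cap K=e$. The \emph{defect} of a $G$-spectrum $Y$ is
\[
D(Y)=\delta\bigl((E\cF_+\wedge Y)^K\bigr),
\]
where the $K$-fixed points are regarded as a genuine $C$-spectrum. The functor $D$ is exact, inverts $\cF$-equivalences and vanishes on spectra induced from $K$. If $K=e$, then $D=\delta$.

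\begin{defn}
A \emph{$G$-system} $B$ consists of connective ring spectra $B_c$, for $c\in C$, with an action of $G$ by ring isomorphisms that covers the translation action on $C$. A \emph{$B$-bimodule} $M$ consists of $(B_c,B_{c+1})$-bimodules $M_c$ with a compatible action of $G$. Their \emph{cyclic smash product} is the $G$-spectrum
\[
U(B;M)=\Bigl|\,[q]\mapsto\bigwedge_{c\in C}\bigl(B_c^{\wedge q}\wedge M_c\bigr)\Bigr|.
\]
The face $d_0$ lets the first copy of $B_c$ act on $M_{c-1}$, the face $d_q$ lets the last copy act on $M_c$, and the other faces multiply adjacent copies. We put $d_B(M)=D(U(B;M))$.
\end{defn}

Equivalences of bimodules are the underlying equivalences. Thus $B$-bimodules are the same as modules over the connective twisted group ring $(B_0\wedge B_1^\op)[K]$.

A non-trivial $H\in\cF$ has a generator $h$ lying over $1\in C$. The geometric diagonal gives
\begin{equation}\label{eq:phiU}
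\Phi^HU(B;M)\simeq\THH(B_0;M_0),
\end{equation}
where $B_0$ acts on the right through $h\colon B_0\cong B_1$. So $U(B;-)$ takes equivalences to $\cF$-equivalences, and $d_B$ is homotopy invariant.

A connective ring spectrum $R$ defines a \emph{constant} $G$-system, with $B_c=R$ and with $G$ acting by identity maps. For $G=C$ its bimodules are ordinary $R$-bimodules. In this case $U(R;M)$ is the construction of \cite{lm}, and $d_R(M)$ is the fibre of the Frobenius map in Theorem \ref{thm:main}(2).

\begin{lem}\label{lem:basic}
Let $B$ be a $G$-system.
\begin{enumerate}
\item The functor $d_B$ is exact.
\item If $M$ is bounded below, then $d_B(M)\simeq\lim_n d_B(\tau_{\leq n}M)$.
\item If $B\to B'$ is a map of $G$-systems and $M$ is a $B'$-bimodule, then $d_B(M)\simeq d_{B'}(M\wedge_BB')$. Here $(M\wedge_BB')_c=M_c\wedge_{B_{c+1}}B'_{c+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $M'\to M$ be a cofibration with quotient $M''$. Filter $U(B;M)$ by the number of indices $c$ at which we use $M_c$ in place of $M'_c$. The bottom layer is $U(B;M')$ and the top layer is $U(B;M'')$. The other layers are wedges indexed by proper non-empty subsets of $C$. As $C$ permutes these subsets freely, those layers are induced from $K$, and $D$ kills them.

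(2) The map $U(B;M)\to U(B;\tau_{\leq n}M)$ becomes arbitrarily highly connected on underlying spectra as $n$ grows. By \eqref{eq:phiU} the same holds on $\Phi^H$ for all $H\in\cF$. After smashing with $E\cF_+$ it therefore holds on all geometric fixed points, and hence on all genuine fixed points. So $(E\cF_+\wedge U(B;M))^K$ is the limit of the corresponding tower of $C$-spectra. Now use that $\delta$ preserves limits.

(3) Consider the bisimplicial $G$-spectrum
\[
([q],[r])\mapsto\bigwedge_{c\in C}\bigl((B'_c)^{\wedge r}\wedge M_c\wedge B_{c+1}^{\wedge q}\wedge B'_{c+1}\bigr).
\]
Realizing first in the $q$-direction gives $U(B';M\wedge_BB')$. Realizing first in the $r$-direction gives $U(B;B'\wedge_{B'}M)$.
\end{proof}

\subsection{Reduction to the residue field}

\begin{defn}
A connective ring spectrum $R$ is \emph{unipotent} if $\pi_0(R)/p$ has a nilpotent ideal with quotient $\F$. A $G$-system $B$ is unipotent if the $B_c$ are. It is \emph{Segal} if it is unipotent and $d_B(M)/p\simeq0$ for every bounded below $M$. A ring spectrum is Segal if its constant $C$-system is.
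\end{defn}

So condition (2) of Theorem \ref{thm:main} says that $R$ is Segal. From now on $V$ denotes an arbitrary wedge of $0$-spheres. For a unipotent system $B$ we write $\F\wedge V$ for the Eilenberg--Mac\,Lane bimodule on which $\pi_0B_0$ and $\pi_0B_1$ act through $\F$ and $K$ acts trivially.

\begin{lem}\label{lem:devissage}
Let $B$ be a unipotent $G$-system.
\begin{enumerate}
\item $B$ is Segal if and only if $d_B(\F\wedge V)/p\simeq0$ for all $V$.
\item If $B$ maps to a Segal $G$-system, then $B$ is Segal.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Lambda=\pi_0(B_0\wedge B_1^\op)[K]$. Since $K$ is a finite $p$-group, $\Lambda/p$ has a nilpotent ideal with quotient $\F$. Let $M$ be bounded below. The homotopy groups of $M/p$ are $\Lambda$-modules killed by $p^2$, so they have finite filtrations by vector spaces on which $\Lambda$ acts through $\F$. Hence $\tau_{\leq n}(M/p)$ is a finite extension of suspensions of bimodules $\F\wedge V$.

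Multiplication by $p$ is null on $\F\wedge V$, so $d_B(\F\wedge V)$ vanishes if it vanishes modulo $p$. If this holds for all $V$, then Lemma \ref{lem:basic}(1) and (2) give $d_B(M)/p\simeq d_B(M/p)\simeq0$. This proves (1).

For (2), let $B\to B'$ be the given map. The bimodule $\F\wedge V$ is restricted from $B'$, and $(\F\wedge V)\wedge_BB'$ is bounded below. Apply Lemma \ref{lem:basic}(3) and part (1).
\end{proof}

\section{Calculations with the prime field}\label{sec:field}

In this section $G=C$. Put $A=\F\wedge\F$, so that $\F$-bimodules are $A$-modules and $A_*$ is the dual Steenrod algebra. Let $\tau_n\in A_{2p^n-1}$ be the Milnor generator dual to $Q_n$; for $p=2$ this means $\xi_{n+1}$. We use two known calculations.
\begin{enumerate}
\item[(B1)] The ring $\THH_*(\F)=\pi_*(\F\wedge_A\F)$ is $\F[\mu]$ with $|\mu|=2$, and the suspension $\sigma\tau_n$ is a non-zero multiple of $\mu^{p^n}$ \cite{bokstedt}.
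\item[(B2)] The Frobenius $\varphi\colon\THH(\F)\to\THH(\F)^{tC}$ induces the inclusion $\F[\mu]\to\F[\mu^{\pm1}]$; see \cite[\S5]{hm} and \cite[\S IV.4]{ns}.
\end{enumerate}
By edgewise subdivision, $d_{\F}(\F)$ is the fibre of the map in (B2). We write $\hom_A$ for the spectrum of $A$-module maps.

\begin{thm}\label{thm:defect}
For bounded below $A$-modules $N$ there is a natural equivalence
\[
\Sigma^{-3}\hom_A(\F,N)\simeq d_{\F}(N).
\]
\end{thm}

\begin{proof}
Write $\Phi(N)=\F\wedge_AN$ and $T(N)=U(\F;N)^{tC}$. There is a fibre sequence $d_{\F}\to\Phi\to T$, so all three functors are exact. By (B2) the group $\pi_kd_{\F}(\F)$ is $\F$ for $k=-3,-5,\ldots$ and is zero otherwise. In degree $-3-2m$ it is generated by the boundary of $\mu^{-1-m}$. By the Yoneda lemma for exact functors, the boundary of $\mu^{-1}$ defines a natural transformation
\[
\eta_N\colon\Sigma^{-3}\hom_A(\F,N)\longrightarrow d_{\F}(N).
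\]

\emph{Step 1: $N=\F$.} By (B1), the spectrum $\hom_A(\F,\F)=\hom_{\F}(\THH(\F),\F)$ has one copy of $\F$ in each degree $-2m\leq 0$ and no other homotopy. So it suffices to find $A$-module maps $\gamma_m\colon\F\to\Sigma^{2m}\F$ with $T(\gamma_m)(\mu^{-1})\neq0$.

Let $P=\tau_{\leq2m}(\F\wedge_A\F)$, so $\pi_*P=\F[x]/x^{m+1}$. There are two maps of commutative $A$-algebras $i_1,i_2\colon\F\to P$. We make $P$ an $\F$-module through $i_1$. The basis $x^n$ then gives a splitting $P\simeq\bigvee_{n=0}^m\Sigma^{2n}\F$ of $\F$-modules, and hence of $A$-modules. Define $\gamma_m$ to be $i_2$ followed by the projection to the last summand.

The $C$-spectrum $U(\F;P)$ is a commutative ring, and $i_1$ and $i_2$ induce ring maps to it. The splitting of $P$ induces splittings of $\Phi(P)$ and $T(P)$ as modules over $\Phi(\F)$ and $T(\F)$. On each summand $\varphi$ is a suspension of the map in (B2). Therefore the ring map $\varphi\colon\pi_*\Phi(P)\to\pi_*T(P)$ is the localization
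\[
\F[\mu,x]/x^{m+1}\longrightarrow\F[\mu^{\pm1},x]/x^{m+1},
\]
and the $n$th summand is spanned by the classes $\mu^kx^n$.

The group $\pi_2(\F\wedge_A\F\wedge_A\F)$ has rank two. Each pair of smash factors contributes a copy of the B\"okstedt class. The classes of the two adjacent pairs form a basis, so by symmetry any two of the three classes do. It follows that $\Phi(i_2)(\mu)=a\mu+bx$ with $a,b\in\F^\times$. As $T(i_2)$ is a ring map,
\[
T(i_2)(\mu^{-1})=(a\mu+bx)^{-1}=\sum_{n=0}^m(-b)^n(a\mu)^{-1-n}x^n.
\]
The coefficient of $x^m$ is non-zero, as required.

\emph{Step 2: $N=\F\wedge V$.} We check that both sides are obtained from their values at $\F$ by smashing with $V$. For the source this follows from (B1), and for $\Phi$ it is clear.

The $C$-spectrum $V^{\wedge p}$ is the wedge of $V$ and an induced spectrum, so $T(\F\wedge V)\simeq(\THH(\F)\wedge V)^{tC}$. The Tate construction commutes with Postnikov limits \cite[Lemma I.2.6]{ns} and with wedges of uniformly bounded spectra. Hence
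\[
T(\F\wedge V)\simeq\lim_n\,\bigl((\tau_{\leq n}\THH(\F))^{tC}\wedge V\bigr).
\]
For fixed $k$ the groups $\pi_k(\tau_{\leq n}\THH(\F))^{tC}$ are finite, and by (B2) so is their limit. Such a tower is pro-isomorphic to a constant one. Thus the limit commutes with smashing with $V$.

\emph{Step 3.} Every Postnikov layer of an $A$-module is a suspension of some $\F\wedge V$. Both sides of $\eta$ are exact and commute with Postnikov limits of bounded below modules, so $\eta$ is an equivalence.
\end{proof}

By Adams and Margolis \cite{am}, the kernel of a surjection of Hopf algebras $A_*\to E_*$ is generated by powers of the Milnor generators. So we can write $A_*=\bigotimes_{i\geq1}A_{(i)}$ and $E_*=\bigotimes_{i\geq1}E_{(i)}$ as algebras, where $A_{(i)}$ is generated by one Milnor generator and $E_{(i)}$ is a quotient of $A_{(i)}$. We call $E_*$ \emph{large} if $E_{(i)}\neq\F$ for infinitely many $i$.

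\begin{lem}\label{lem:ext}
Let $N$ be a bounded below $A$-module such that $\pi_*N$ is a free module over a large quotient $E_*$ of $A_*$. Then $\hom_A(\F,N)\simeq0$.
\end{lem}

\begin{proof}
The universal coefficient spectral sequence \cite[Theorem IV.4.1]{ekmm} converges conditionally, so it suffices to show that $\Ext_{A_*}^{s}(\F,\pi_*N)=0$ for all $s$.

Write $\pi_*N=E_*\otimes J$ with $J$ a bounded below graded vector space. Put $N_m=\bigotimes_{i\leq m}E_{(i)}\otimes J$. Then $\pi_*N$ is the limit of the surjective tower $(N_m)$. By the Milnor sequence it is enough to show that the tower $\Ext^s_{A_*}(\F,N_m)$ is pro-zero for each $s$.

Given $m$, choose $m'$ such that $E_{(i)}\neq\F$ for more than $s$ indices $i$ with $m<i\leq m'$. Let $A'=\bigotimes_{i>m'}A_{(i)}$. Over each $A_{(i)}$ the module $\F$ has a resolution by finitely generated free modules. Therefore
\[
\RHom_{A_*}(\F,N_{m'})\simeq\RHom_{A'}\Bigl(\F,\ \bigotimes_{i\leq m'}\RHom_{A_{(i)}}(\F,E_{(i)})\otimes J\Bigr),
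\]
with $A'$ acting trivially on the second argument. The map to $\RHom_{A_*}(\F,N_m)$ is induced by the augmentations $E_{(i)}\to\F$ for $m<i\leq m'$.

If $E_{(i)}\neq\F$, then its socle lies in positive degrees. So
\[
\RHom_{A_{(i)}}(\F,E_{(i)})\longrightarrow\RHom_{A_{(i)}}(\F,\F)
\]
is zero on $H^0$, and it factors through a complex of vector spaces in cohomological degrees $\geq1$. The tensor product of these maps factors through a complex in degrees $>s$. The functor $\RHom_{A'}(\F,-)$ preserves this bound, so the transition map is zero on $\Ext^s$.
\end{proof}

\begin{cor}\label{cor:criterion}
A unipotent ring spectrum $R$ is Segal if and only if
\[
\hom_A\bigl(\F,(\F\wedge_R\F)\wedge V\bigr)\simeq0\quad\text{for all }V.
\]
This holds if the $A_*$-module $\pi_*(\F\wedge_R\F)$ is free over a large quotient of $A_*$.
\end{cor}

\begin{proof}
Lemma \ref{lem:basic}(3), applied to $R\to\F$, gives $d_R(\F\wedge V)\simeq d_{\F}((\F\wedge_R\F)\wedge V)$. Now use Lemma \ref{lem:devissage}(1), Theorem \ref{thm:defect} and Lemma \ref{lem:ext}.
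\end{proof}

\section{Change of groups}\label{sec:groups}

We return to an arbitrary extension $1\to K\to G\to C\to1$ of finite $p$-groups.

\begin{thm}\label{thm:groups}
If $R$ is a Segal ring spectrum, then its constant $G$-system is Segal.
\end{thm}

The proof uses a model for the $C$-space $E\cF/K$. Let $K_c\subset G$ be the coset lying over $c\in C$. The $K$-biset $K_1$ defines a simplicial $C$-set
\[
\mathcal{N}_q=\prod_{c\in C}(K^q\times K_1),
\]
with the same structure maps as a cyclic smash product, and with $C$ permuting the factors.

\begin{lem}\label{lem:component}
The $C$-space $|\mathcal{N}|$ is the disjoint union of a model for $E\cF/K$ and another $C$-space.
\end{lem}

\begin{proof}
Let $\mathcal{E}_q=\prod_{c\in C}K_c^{q+1}$, with faces deleting and degeneracies repeating entries. The group $G$ acts by left multiplication, permuting the cosets. Thus $\mathcal{E}$ is a product of $p$ contractible simplicial sets, and $K$ acts freely on each. A non-trivial $H\in\cF$ permutes the factors freely and transitively, so $\mathcal{E}^H$ is contractible. If $H\notin\cF$, then $\mathcal{E}^H$ is empty. Hence $|\mathcal{E}|$ is a model for $E\cF$.

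Send $(h_{c,0},\ldots,h_{c,q})_{c}\in\mathcal{E}_q$ to
\[
\bigl(h_{c,0}^{-1}h_{c,1},\ \ldots,\ h_{c,q-1}^{-1}h_{c,q},\ h_{c,q}^{-1}h_{c+1,0}\bigr)_{c}\in\mathcal{N}_q.
\]
This map is simplicial and equivariant along $G\to C$. It identifies $\mathcal{E}/K$ with the set of tuples whose product in cyclic order is the identity element of $G$. Both this set and its complement are preserved by $C$ and by the simplicial operators.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:groups}]
By Lemma \ref{lem:devissage}(1) we need only consider $M=\F\wedge V$. The group $K$ acts trivially on $R$ and on $M$. So the cyclic smash product for $G$ is $\cF$-equivalent to the inflation of the $C$-spectrum $Z=U(R;M)$. The projection formula and the Adams isomorphism \cite[\S II.7]{lms} give an equivalence of $C$-spectra
\[
(E\cF_+\wedge\mathrm{inf}\,Z)^K\simeq(E\cF/K)_+\wedge Z.
\]
By Lemma \ref{lem:component} this is a retract of
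\[
|\mathcal{N}|_+\wedge U(R;M)\cong U\bigl(R\wedge K_+;\,M\wedge(K_1)_+\bigr).
\]
The group ring $R\wedge K_+$ is unipotent, because $K$ is a finite $p$-group. It maps to $R$, so it is Segal by Lemma \ref{lem:devissage}(2) for the group $C$. Thus $\delta$ of the last spectrum vanishes modulo $p$, and so does $\delta$ of its retract.
\end{proof}

The next lemma is a form of the usual filtration by isotropy type. If $L\leq K$ and $N_G(L)\not\leq K$, then the Weyl group $W=N_G(L)/L$ surjects onto $C$. So the defect of a $W$-spectrum is defined.

\begin{lem}\label{lem:isotropy}
Let $Y$ be a $G$-spectrum. Assume that $D(\Phi^LY)/p\simeq0$ for every $L\leq K$ with $N_G(L)\not\leq K$. Then $Y^G\to(Y^K)^{hC}$ is a $p$-adic equivalence.
\end{lem}

\begin{proof}
We have to show that $\delta(Y^K)/p\simeq0$. Let $L_1,\ldots,L_r$ represent the $G$-conjugacy classes of subgroups of $K$, listed by non-decreasing order. Let $\cG_j$ be the family of those $H\leq G$ for which $H\cap K$ is conjugate to some $L_i$ with $i\leq j$. Then $\cG_0$ is empty and $\cG_r$ contains all subgroups. So $Y^K$ has a finite filtration with layers $(E_j\wedge Y)^K$, where $E_j$ is the cofibre of $(E\cG_{j-1})_+\to(E\cG_j)_+$.

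Put $L=L_j$, $N=N_G(L)$ and $W=N/L$. Consider the two families of subgroups $H\leq N$ defined by $H\cap K\lneq L$ and by $H\cap K\leq L$. Let $E'$ be the cofibre of the map between their universal spaces, with disjoint base points added. These families are contained in $\cG_{j-1}$ and $\cG_j$, respectively, which gives a map
\[
G_+\wedge_NE'\longrightarrow E_j.
\]
If $H\cap K$ is not conjugate to $L$, both sides have contractible $H$-fixed points. Otherwise there is exactly one coset $gN$ with $H\cap K=gLg^{-1}$. It is fixed by $H$, and the map on $H$-fixed points is an equivalence $S^0\to S^0$. So the map is a $G$-equivalence.

If $N\leq K$, then $(E_j\wedge Y)^K$ is an induced $C$-spectrum and $\delta$ kills it. Otherwise $NK=G$, and the Wirthm\"uller isomorphism and the definition of $\Phi^L$ give
\[
(E_j\wedge Y)^K\simeq(E'\wedge Y)^{N\cap K}\simeq\bigl((E\cF_W)_+\wedge\Phi^LY\bigr)^{(N\cap K)/L}.
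\]
Here $\cF_W$ is the family of subgroups of $W$ that meet $(N\cap K)/L$ trivially. Applying $\delta$ yields $D(\Phi^LY)$, which vanishes modulo $p$.
\end{proof}

\section{Fixed points of Loday constructions}\label{sec:proof}

Let $R$ be as in Theorem \ref{thm:main}. A map to the circle cuts a Loday construction into a cyclic smash product, and this gives the following result.

\begin{prop}\label{prop:cut}
Assume that $R$ is Segal. Let $G\to C$ be a surjection of finite $p$-groups, and let $X$ be a free simplicial $G$-set with a $G$-map $f\colon|X|\to S^1_\rot$. Then $D(\cL^G_{X,S}(R;M))/p\simeq0$ for all finite $G$-subsets $S\subset X_0$ and all bounded below $R$-modules $M$.
\end{prop}

\begin{proof}
Identify $S^1_\rot$ with $\mathbb{R}/p\Z$. Let $X(c)$ and $X'(c)$ be the singular simplicial sets of the preimages of the open arcs $(c-\frac14,c+\frac14)$ and $(c-\frac14,c+\frac54)$. Let $S(c)$ consist of the points of $S$ lying over $[c,c+1)$; these are vertices of $X'(c)$.

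By excision, $|X|$ is weakly equivalent to the homotopy colimit of the cyclic diagram of inclusions $X(c)\to X'(c)\leftarrow X(c+1)$. This homotopy colimit is the diagonal of the bisimplicial free $G$-set
\[
[q]\mapsto\coprod_{c\in C}\bigl(X(c)^{\sqcup q}\sqcup X'(c)\bigr).
\]
Its map to the singular simplicial set of $|X|$ is a $G$-map under $S$. By (L2),
\[
\cL^G_{X,S}(R;M)\simeq U(B;M'),\qquad B_c=\cL_{X(c)}(R),\quad M'_c=\cL_{X'(c),S(c)}(R;M).
\]
The bimodule $M'$ is bounded below, as $S$ is finite. The ring $\pi_0B_c$ is a tensor power of $\pi_0R$, so $\pi_0(B_c)/p=\F$. Collapsing each $X(c)$ to a point maps $B$ to the constant $G$-system of $R$. Hence $B$ is Segal by Theorem \ref{thm:groups} and Lemma \ref{lem:devissage}(2).
\end{proof}

For the converse we use a periodicity argument.

\begin{lem}\label{lem:unit}
Let $Y$ be a connective commutative $C$-ring spectrum whose underlying $\pi_0$ is $\F$. Let $\psi\colon\Phi^CY\to Y^{tC}\to\F^{tC}$ be the resulting ring map. If $\delta(Y)/p\simeq0$, then $\psi$ is zero on $\pi_{2k}$ for all $k>0$.
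\end{lem}

\begin{proof}
Every non-zero class of even degree in $\pi_*\F^{tC}$ is a unit. So if the claim fails, some $u\in\pi_{2k}Y^{tC}$ with $k>0$ maps to a unit. Each $(\Sigma^n\pi_nY)^{tC}$ is a module over $\F^{tC}$, so $u$ acts invertibly on it. Passing to the Postnikov limit shows that $u$ is a unit.

Thus $Y^{tC}/p\simeq\Phi^CY/p$ is both periodic and bounded below, so it is zero. This is impossible, because $p$ is not invertible in $\pi_0\F^{tC}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $N=\F\wedge_R\F$. Then $A_*\to\pi_*N$ is a map of connected commutative Hopf algebras. Let $I$ be its kernel and $E_*$ its image. The map $\pi_*\hom_R(\F,\F)\to\pi_*\hom_\sph(\F,\F)$ is dual to $A_*\to\pi_*N$, so a Steenrod operation is $R$-linear exactly when it annihilates $I$. Since $I$ is generated by powers of Milnor generators, $Q_n$ is $R$-linear if and only if $\tau_n\notin I$.

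\smallskip
(1)$\Rightarrow$(2). By (1) the quotient $E_*$ is large. A connected Hopf algebra is free over each of its sub-Hopf algebras \cite[Theorem 4.4]{mm}, so $\pi_*N$ is free over $E_*$. Apply Corollary \ref{cor:criterion}.

\smallskip
(2)$\Rightarrow$(3). Let $Y=\cL^G_{X,S}(R;M)$. We use induction on the order of $G$. For $G\neq e$, choose a surjection $G\to C$ with a $G$-map $|X|\to S^1_\rot$, and let $K$ be its kernel. For $L\leq K$ this map factors through $|X/L|$, equivariantly for the Weyl group. By (L3) and Proposition \ref{prop:cut}, the hypothesis of Lemma \ref{lem:isotropy} holds. So the first map in
\[
Y^G\longrightarrow(Y^K)^{hC}\longrightarrow(Y^{hK})^{hC}=Y^{hG}
\]
is a $p$-adic equivalence. The second is one by (L1) and induction.

\smallskip
(3)$\Rightarrow$(4). Take $G=C$, $X=S^1_\rot$, $S=X_0$ and $M=\F$. The Loday construction is then $Y=U(R;\F)$, and $\Phi^CY=\THH(R;\F)$. The map $\psi$ factors through $\THH(\F)$, where $\mu$ is sent to a unit by (B2). As $\THH_*(\F)=\F[\mu]$, Lemma \ref{lem:unit} gives (4).

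\smallskip
(4)$\Rightarrow$(1). Suppose that $\tau_n\in I$. Let $J$ and $J'$ be the fibres of $A\to N$ and $A\to\F$. Then $\tau_n\in\pi_*J'$ lifts to $\pi_*J$. The spectra $\Sigma\F\wedge_AJ$ and $\Sigma\F\wedge_AJ'$ are the reduced summands of $\F\wedge_AN\simeq\THH(R;\F)$ and of $\THH(\F)$, and $\sigma$ is induced by $J'\to\F\wedge_AJ'$. By naturality $\sigma\tau_n$ lifts to $\THH_*(R;\F)$. It is non-zero by (B1), which contradicts (4).
\end{proof}

\begin{rem}
The converse uses coefficients in $\F$. We do not claim that the Segal conjecture for the single spectrum $\THH(R)$ implies condition (1). The theorem also says nothing about actions with fixed points, such as the circle with flip action.
\end{rem}

\section{Tori, graphs and spheres}\label{sec:examples}

\subsection{Examples of rings}
The operation $Q_0$ is $\Z$-linear. For $n\geq1$ the operation $Q_n$ is, up to a unit, the first $k$-invariant of connective Morava K-theory $k(n)$, which is an $MU$-module. So $MU$ satisfies condition (1) of Theorem \ref{thm:main}. Lemma \ref{lem:devissage}(2) now gives the following.

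\begin{cor}\label{cor:mu}
Every unipotent ring spectrum with a ring map to $MU_{(p)}$ is Segal.
\end{cor}

This covers $\sph$, $MU$, $MSU$, $MSp$ and $X(n)$. More generally, it covers the Thom spectrum of every loop map $\Omega Z\to BU$ for which $\pi_1Z$ is a finite $p$-group.

\begin{ex}
Suppose that $R$ is unipotent, that $H_*(R;\F)\to A_*$ is injective, and that $A_*$ is free over the image. As $\F\wedge_R\F\simeq\F\wedge_{\F\wedge R}A$, we get
\[
\pi_*(\F\wedge_R\F)\cong\F\otimes_{H_*(R;\F)}A_*.
\]
This quotient is large for $BP$. At $p=2$ it is also large for Mahowald's Thom spectra $y(n)$, whose homology is $\mathbb{F}_2[\xi_1,\ldots,\xi_n]$. So these rings are Segal by Corollary \ref{cor:criterion}.
\end{ex}

\begin{ex}
An $R$-linear $Q_n$ annihilates $1\in H^0(R;\F)$. So the conditions of Theorem \ref{thm:main} fail for $\Z$ and $ku$, and for $ko$ and $tmf$ at $p=2$.
\end{ex}

\subsection{Examples of spaces}

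\begin{lem}
Let $G$ be a finite $p$-group. Simplicial models of the following $G$-spaces are circular:
\begin{enumerate}
\item a torus $T^n$ that contains $G$, with the translation action;
\item a free $G$-complex of dimension at most one;
\item a closed oriented surface with a free action that preserves the orientation;
\item a free $G$-complex that maps equivariantly to a circular one.
\end{enumerate}
\end{lem}

\begin{proof}
Let $H\leq G$ be non-trivial and choose a surjection $H\to C$. In case (1) it extends to a character $T^n\to S^1$, which is the required map. In cases (2) and (3) we need a section of the circle bundle $X\times_HS^1_\rot\to X/H$. Its Euler class is $p$-torsion and $H^2(X/H;\Z)$ is torsion-free, so a section exists. Case (4) is clear.
\end{proof}

In particular every finite $p$-group occurs in Theorem \ref{thm:main}(3). Taking $R=\sph$ and $X=S=G$ gives the Segal conjecture for the norm $N_e^GM$ of any bounded below spectrum $M$.

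\begin{cor}\label{cor:torus}
Let $R$ satisfy the conditions of Theorem \ref{thm:main}, for instance $R=MU$. For every $n$ and every finite $p$-subgroup $G<T^n$ the map
\[
(T^n\otimes R)^G\longrightarrow(T^n\otimes R)^{hG}
\]
is a $p$-adic equivalence. Consequently there is a $p$-adic equivalence
\[
\lim_k\,(T^n\otimes R)^{(\Z/p^k)^n}\simeq(T^n\otimes R)^{hT^n},
\]
where the limit is taken along the inclusions of fixed points.
\end{cor}

\begin{proof}
The first claim is a case of Theorem \ref{thm:main}(3). The homotopy colimit of the quotients $T^n/(\Z/p^k)^n$ has the mod $p$ homology of a point. So the limit of the homotopy fixed points for these subgroups is $p$-adically $(T^n\otimes R)^{hT^n}$.
\end{proof}

For $R=\sph$ the limit in Corollary \ref{cor:torus} is the one studied in \cite{cdd}. We can also combine the theorem with the algebraic Loday construction.

\begin{cor}
Let $R$ satisfy the conditions of Theorem \ref{thm:main}, with $\pi_0R=\Z$, and let $X$ be a finite circular simplicial $G$-set. Then the $p$-completion of $\cL^G_X(R)^{hG}$ is connective, and its $\pi_0$ is the $p$-completed Burnside ring of $G$.
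\end{cor}

\begin{proof}
The $G$-spectrum $\cL_X^G(R)$ is connective. By \cite[Proposition 6.2]{lrz}, applying $\underline{\pi}_0$ to each simplicial level gives a box product of copies of $N_e^G\Z$. This is the Burnside Tambara functor, which is the unit for the box product. So $\pi_0\cL_X^G(R)^G$ is the Burnside ring. Now apply Theorem \ref{thm:main}(3).
\end{proof}

\subsection{Spheres}
A free $C$-complex $X$ is circular exactly when the Euler class of $X\times_CS^1_\rot\to X/C$ vanishes. For $MU$ this condition is close to necessary.

\begin{prop}
Let $X$ be a finite free simplicial $C$-set, let $S\subset X_0$ be one orbit, and put $Y=\cL^C_{X,S}(MU;\F)$. If the mod $p$ Euler class $x\in H^2(X/C;\F)$ is non-zero, then $Y^C\to Y^{hC}$ is not a $p$-adic equivalence.
\end{prop}

\begin{proof}
By (L3) there is a map $(X/C)_+\wedge MU\to\Phi^CY$. It defines a complex orientation $z_1$ of the ring spectrum $F((X/C)_+,\Phi^CY)$. Restricting to the point $S/C$ gives a second, constant orientation $z_0$. Let $a\in(\Phi^CY)^{2-2p}(X/C)$ be the coefficient of $z_0^p$ in the expansion of $z_1$.

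We compute its image under $\psi\colon\Phi^CY\to\F^{tC}$. Let $z$ be the mod $p$ Euler class of the universal line bundle $\ell$, and let $t\in H^2(BC;\F)$ be that of the standard character. Let $\rho$ be the bundle over $X/C$ associated with the covering $X$ and the complex regular representation, and let $\bar\rho$ be its reduced summand. The group $C$ acts on the fibres of $\bar\rho$, and the equivariant Chern roots are $j(t+x)$ for $1\leq j<p$, with a suitable sign convention for $x$.

The smash power of the Thom class of $\ell$, indexed by the fibres of $X\to X/C$, is a Thom class of $\ell\otimes\rho$. Its geometric fixed points give $z_1$. Hence $\psi(z_1)$ is $z$ times the quotient of the Euler classes of $\ell\otimes\bar\rho$ and $\bar\rho$:
\[
\psi(z_1)=z\prod_{j=1}^{p-1}\frac{z+j(t+x)}{j(t+x)}=z-(t+x)^{1-p}z^p.
\]
Setting $x=0$ gives $\psi(z_0)$. So
\[
\psi(a)=t^{1-p}-(t+x)^{1-p}\equiv-t^{-p}x\pmod{x^2},
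\]
and this class has skeletal filtration exactly $2$.

On the other hand, $\Phi^CY$ is an $\F$-algebra, and $\psi$ is $\F$-linear for the induced structure on its target. So $a$ has components in the groups $H^j(X/C;\pi_{2p-2+j}\Phi^CY)$, and $\psi$ acts on them through the coefficients. The component with $j=2$ shows that $\psi$ is non-zero on $\pi_{2p}$. Now apply Lemma \ref{lem:unit}.
\end{proof}

Thus Theorem \ref{thm:main}(3) does not extend to the free linear actions of $C$ on spheres of dimension at least two.

\end{document}
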